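# The Stokes and Lamé systems in arbitrary convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet problem for the Stokes system has full $H^2\times H^1$ regularity in every bounded convex domain of $\mathbb R^n$. The velocity gradient and the pressure are bounded pointwise by the Riesz potential of the force. Both results also hold for the Lamé system, uniformly in the incompressible limit. We deduce the $L^q$ Stokes resolvent estimate in convex domains for all $1<q<\infty$ and all $n\ge2$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded convex domain. For the Laplacian, convexity alone gives square-summable second derivatives and, for good data, a bounded gradient. In the Neumann case the gradient bound is due to Maz'ya [13]. The proofs use the maximum principle or the sign of a boundary term in Bernstein's identity. Neither tool is available for the problem
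$$-\Delta u+\nabla p=f,\quad \operatorname{div}u+\kappa p=0\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=0,\quad \int_\Omega p=0. \tag{1.1}$$
Here $0\le\kappa\le\kappa_0$. The case $\kappa=0$ is the Stokes system, and $\kappa>0$ is the Lamé system with Poisson ratio $(1-\kappa)/2$.

We state our estimates for variational solutions with bounded data; they extend by density. In Theorems A and B, the constant $C$ depends only on $n,q,\kappa_0$ and an upper bound for the ratio of the diameter of $\Omega$ to its inradius.

**Theorem A.** *For $1<q\le2$,*
$$\|\nabla^2u\|_{L^q(\Omega)}+\|\nabla p\|_{L^q(\Omega)}\le C\|f\|_{L^q(\Omega)}.$$

**Theorem B.** *For every $x\in\Omega$,*
$$|\nabla u(x)|+|p(x)|\le C\int_\Omega\frac{|f(y)|}{|x-y|^{n-1}}\,dy. \tag{1.2}$$
*If $f=\operatorname{div}F$, then $\|\nabla u\|_{L^q}+\|p\|_{L^q}\le C\|F\|_{L^q}$ for all $1<q<\infty$.*

**Theorem C.** *Let $1<q<\infty$, $\lambda\ne0$ and $|\arg\lambda|\le\vartheta<\pi$. The solution $u\in H^1_0(\Omega)$ of $\lambda u-\Delta u+\nabla p=f$, $\operatorname{div}u=0$, satisfies*
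$$|\lambda|\,\|u\|_{L^q(\Omega)}\le C(\Omega,q,\vartheta)\|f\|_{L^q(\Omega)}.$$

In particular, the Stokes operator on $L^2_\sigma(\Omega)$ has domain $H^2\cap H^1_0\cap L^2_\sigma$, and the Stokes semigroup is bounded analytic on $L^q_\sigma(\Omega)$ for $1<q<\infty$. The stress in (1.1) is bounded whenever $f$ lies in the Lorentz space $L^{n,1}$. The known corner singularities show that Theorem A fails for $q>2$, already in convex polygons.

### Previous results

*Second derivatives.* The $H^2$ estimate for the Stokes system is due to Kellogg and Osborn [10] in convex polygons and to Dauge [5] in convex polyhedra; see also [15]. Brenner and Sung [2] treat the Lamé system in convex polygons, uniformly in $\kappa$. Results for rough domains such as [1] require a small multiplier norm of the boundary. In general convex domains the estimate is known for Neumann-type conditions [8, 20], and Tolksdorf [20] records the Dirichlet case as unknown.

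*Gradients.* Boundedness of the gradient for the Stokes system was proved by Kozlov and Maz'ya in planar convex domains (see [16, §2.3]) and by Maz'ya and Rossmann in convex polyhedra [15]. In three dimensions, the theory for Lipschitz domains gives $W^{1,q}$ estimates for $3/2-\epsilon<q<3+\epsilon$ [3].

*The resolvent.* Theorem C answers a question of Maz'ya ([14, Problem 66]; see [20]). Shen [19] recently settled the case $n=3$; see also [9] for planar Lipschitz domains. For $n\ge4$ the known range was the one for Lipschitz domains, $|1/q-1/2|<1/(2n)+\epsilon$ [18].

To my knowledge, Theorem A is new for general convex domains, Theorem B is new for $n\ge3$, and Theorem C is new for $n\ge4$.

### Method

We show that the gradient decays towards a boundary point at a rate proportional to the deviation of $\Omega$ from a half-space. This decay exactly compensates for the concentration of curvature.

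At almost flat scales the decay comes from a positivity property of the half-space Poisson kernel. This step is in the spirit of the asymptotic formulas of Kozlov and Maz'ya [11]. At almost conical scales it comes from a spectral gap, which for $n=3$ goes back to Kozlov, Maz'ya and Schwab [12]; we give a short proof for all $n$. As in quantitative stratification, monotonicity of a volume ratio divides all scales into boundedly many intervals of these two types.

## 2. Notation and the main local estimate

Normalize $\operatorname{diam}\Omega=1$. The symbols $\lesssim$, $O(\cdot)$, $c$ and $C$ involve constants as in Theorem A, unless stated otherwise. For $x\in\overline\Omega$ and $r\le4$, the convex set $\Omega\cap B(x,r)$ contains a ball of radius $cr$. We use two standard facts; see [6, Chapters III and IV].

**(F1)** Let $D$ be convex, with inradius comparable to its diameter. Bogovskii's operator $\mathcal B$ satisfies $\mathcal Bg\in W^{1,s}_0(D)$, $\operatorname{div}\mathcal Bg=g$ and $\|\nabla\mathcal Bg\|_s\lesssim\|g\|_s$, for $g$ of mean zero and $1<s<\infty$.

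By duality, if $\nabla p=\operatorname{div}F$ and $p$ has mean zero, then $\|p\|_s\lesssim\|F\|_s$. By interpolation the same holds in weak $L^s$. Also, the Dirichlet problem $-\Delta u+\nabla p=\operatorname{div}F$, $\operatorname{div}u+\kappa p=g$, with $\int g=0$, has a solution satisfying $\|\nabla u\|_2+\|p\|_2\lesssim\|F\|_2+\|g\|_2$.

**(F2)** Solutions of the homogeneous system are smooth in the interior and up to flat parts of the boundary where $u=0$. On a smaller ball or half-ball, $\nabla u$, $p$ and their derivatives are bounded in terms of $\|\nabla u\|_2+\|p\|_2$. Moreover $u$ is biharmonic. For the inhomogeneous system, on interior balls,
$$\|\nabla^2u\|_{L^s(B_r)}\lesssim\|f\|_{L^s(B_{2r})}+r^{-1}\|\nabla u\|_{L^s(B_{2r})}.$$
These estimates are uniform in $\kappa$, since the problem is elliptic in the sense of Agmon–Douglis–Nirenberg throughout $[0,\kappa_0]$.

In Sections 2–5, fix a boundary point and choose coordinates so that it is the origin and $\Omega\subset\mathbb R^n_+=\{x_n>0\}$. Write $x=(x',x_n)$, $\hat x=x/|x|$ and $\Omega_r=\Omega\cap B_r$. Let $B'_r$ denote a ball in $\mathbb R^{n-1}$ and $\mathbb S_+$ the upper unit hemisphere. Put
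$$\beta(r)=\frac12-\frac{|\Omega_r|}{|B_r|},\qquad \tau(r,R)=\int_r^R\beta(s)\frac{ds}s .$$
The function $\beta$ is continuous, takes values in $[0,\frac12]$, and is nondecreasing by convexity.

A *solution in $\Omega_R$* is a pair $U=(u,p)\in H^1\times L^2$ that solves the homogeneous system in $\Omega_R$, with $u=0$ on $\partial\Omega\cap B_R$. For $r\le R\le1$, let $\bar p(r)$ be the mean of $p$ on $\Omega_r$, and set
$$N(r)=r^{-n/2}\|\nabla u\|_{L^2(\Omega_r)},\qquad S(r)=N(r)+|\bar p(r)|.$$
By (F1) and the divergence equation,
$$r^{-n/2}\|p-\bar p(r)\|_{L^2(\Omega_r)}\lesssim N(r),\qquad \kappa S(r)\lesssim N(r). \tag{2.1}$$

**Theorem 2.1.** *There is $c>0$ such that, with $\Gamma(\tau)=e^{-c\tau}+\kappa e^{-c\kappa\tau}$, every solution in $\Omega_R$ satisfies, for $0<r\le R\le1$,*
$$N(r)\lesssim N(R),\qquad S(r)\lesssim S(R),\qquad N(r)\lesssim\Gamma(\tau(r,R))\,S(R).$$

Note that $\int_0^\infty\Gamma\lesssim1$ uniformly in $\kappa$. We shall derive the theorem from the two inequalities
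$$S(r)+\int_r^R\beta N\,\frac{ds}s\le CS(R), \tag{I}$$
$$N(r)+\int_r^R\beta N\,\frac{ds}s\le CN(R)+C\kappa\,\tau(r,R)S(R). \tag{II}$$
By (2.1), they hold when $R/r$ is bounded. If both hold on two adjacent intervals, then both hold on the union, with a larger constant.

## 3. Almost flat scales

Put $b(r)=\beta(8r)$.

**Lemma 3.1.** *If $b(r)$ is small enough, then $\Omega_r=\{x\in B_r:x_n>\varphi(x')\}$, where $\varphi\ge0$ is convex, $\varphi(0)=0$, and $|\nabla\varphi|\lesssim b(r)$ on $B'_r$.*

*Proof.* If a point is not in $\Omega$, half of every ball centred there misses $\Omega$. Hence, for small $b(r)$, the domain contains $B'_{4r}\times\{r\}$. On $B'_{4r}$ define $\varphi(x')=\inf\{x_n:x\in\Omega\}$. Then $\int_{B'_{4r}}\varphi\le|B_{8r}|\,b(r)$. Convexity gives $\sup_{B'_{2r}}\varphi\lesssim rb(r)$, and then the gradient bound. ∎

Let $J=\operatorname{diag}(1,\dots,1,\frac\kappa{1+\kappa})$. The solutions in $\mathbb R^n_+$ with linear velocity are
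$$\ell_t=\Big(x_nJt,\ -\frac{t_n}{1+\kappa}\Big),\qquad t\in\mathbb R^n .$$
For these solutions $\partial_nu-pe_n=t$. For a pair $V=(v,\pi)$ define
$$[V]_r=r^{-n/2}\big(\|\nabla v\|_{L^2(\Omega_r)}+\|\pi\|_{L^2(\Omega_r)}\big),\qquad E(r)=\min_t\,[U-\ell_t]_r .$$
By (2.1), $E(r)\lesssim N(r)$, and a minimizer satisfies $|Jt|\lesssim N(r)$.

**Lemma 3.2.** *There is $\theta\in(0,\frac1{64}]$ such that $E(\theta r)\le\theta^{3/4}E(r)+Cb(r)N(r)$ for all $r\le R$.*

*Proof.* Rescale to $r=1$. Since $E\lesssim N$, we may assume that $b=b(1)$ is small. Let $t$ minimize $E(1)$.

In the coordinates $y=(x',x_n-\varphi(x'))$, the transformed pair $\tilde U$ satisfies
$$-\Delta\tilde u+\nabla\tilde p=\operatorname{div}F,\qquad\operatorname{div}\tilde u+\kappa\tilde p=g\qquad\text{in }B^+_{1/2}.$$
Subtracting $\bar p(1)$ in the first equation before changing variables shows that $\|F\|_2+\|g\|_2\lesssim bN(1)$. Redefine $g$ as a constant outside $B^+_{1/4}$ so that it has mean zero, and let $W$ be the solution in $B^+_{1/2}$ given by (F1).

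Then $\tilde U-W-\ell_t$ is a solution in $B^+_{1/4}$ of norm $\lesssim E(1)+bN(1)$. By (F2), its gradient and pressure differ on $B_\theta^+$ from those of some $\ell_{\tilde t}$ by at most $C\theta(E(1)+bN(1))$. Since $|J(t+\tilde t)|\lesssim N(1)$, returning to the variables $x$ gives
$$E(\theta)\le C\theta E(1)+C_\theta\,bN(1).$$
Now choose $\theta$ small. ∎

**Proposition 3.3.** *There is $\epsilon>0$ such that (I) and (II) hold whenever $\beta(R)\le\epsilon$.*

*Proof.* Let $r_k=\theta^kR/8$. A subscript $k$ on $b,E,N,S$ means evaluation at $r_k$. Thus $b_k\le\epsilon$.

*Step 1: a dual functional.* For $h\in\mathbb R^n$ put $\psi=h\cdot x/|x|^n$ and
$$M(x)=|x|^{-n}(2\kappa I+n\,\hat x\otimes\hat x),\qquad K_h=x_nMh,\qquad Q_h=-2\partial_n\psi .$$
Since $K_h=(1+2\kappa)x_n|x|^{-n}h-x_n\nabla\psi$, the pair $Z_h=(K_h,Q_h)$ solves the homogeneous system away from $0$.

Write $\mathcal L(z,Q)=(-\Delta z+\nabla Q,\,-\operatorname{div}z-\kappa Q)$. For $V=(v,\pi)$ and smooth $Z=(z,Q)$, Green's formula reads
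$$\int_DV\cdot\mathcal LZ=\mathfrak a(V,Z)-\int_{\partial D}v\cdot(\partial_\nu z-Q\nu), \tag{3.1}$$
where $\mathfrak a(V,Z)=\int_D(\nabla v:\nabla z-Q\operatorname{div}v-\pi\operatorname{div}z-\kappa\pi Q)$.

Fix $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/2}$. Let $\eta_r=\eta(\cdot/r)$ and $c_\kappa=(1+2\kappa)|\mathbb S_+|$. Define $\Lambda_r(V)\in\mathbb R^n$ by
$$\Lambda_r(V)\cdot h=-c_\kappa^{-1}\int_{\Omega_r\setminus B_{r/2}}V\cdot\mathcal L(\eta_rZ_h).$$

Suppose for a moment that $\Omega=\mathbb R^n_+$ and $V=\ell_t=(x_na,p_0)$. Green's formula turns the integral into
$$\int_{\mathbb S_+}\big(-n\,x_na\cdot K_h-Q_h\,x_na\cdot x+p_0K_h\cdot x\big)=-c_\kappa(a-p_0e_n)\cdot h=-c_\kappa\,t\cdot h .$$
Here we used $a_n=-\kappa p_0$, and that the means of $x_ix_j$ and $x_n^2(a\cdot x)(h\cdot x)$ on $\mathbb S_+$ are $\delta_{ij}/n$ and $(a\cdot h+2a_nh_n)/(n(n+2))$.

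For the actual domain it follows that $\Lambda_{r_k}(\ell_t)=t+O(b_k|t|)$. So there is a unique $t_k$ with $\Lambda_{r_k}(U-\ell_{t_k})=0$.

Put $m_k=E_k+b_kN_k$. Let $t$ minimize $E_k$, and write $U-\ell_t=(v,\pi)$. The function $v+\varphi Jt$ vanishes on the graph, so Poincaré's inequality gives $|\Lambda_{r_k}(U-\ell_t)|\lesssim m_k$. Hence $[U-\ell_{t_k}]_{r_k}\lesssim m_k$. In particular,
$$|Jt_k|\lesssim N_k\lesssim|Jt_k|+m_k,\qquad |t_k|\lesssim S_k\lesssim|t_k|+m_k. \tag{3.2}$$

*Step 2: the recursion.* Rescale to $r_k=1$. Put $\zeta=\eta_1-\eta_\theta$ and $a=Jt_k$. Apply (3.1) in $\Omega_1$ to $V=U-\ell_{t_k}$ and $Z=\zeta Z_h$, where $|h|=1$.

The field $z_0=\varphi\zeta Mh$ has Lipschitz norm $O(b_k)$, and $z-z_0\in H^1_0(\Omega_1)$. Since $V$ satisfies the homogeneous equations,
$$\mathfrak a(V,Z)=\mathfrak a(V,(z_0,0))=O(b_km_k).$$
On the graph, $v=-\varphi a$ and $\nu\,d\sigma=(\nabla\varphi,-1)\,dx'$. Therefore
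$$\int_{\partial\Omega_1}v\cdot(\partial_\nu z-Q\nu)=\int_{x_n=0}\varphi\zeta\,a\cdot(\partial_nK_h-Q_he_n)\,dx'+O(b_k^2N_k).$$
The last integral equals $c_\kappa\,a\cdot A_kh$, where
$$A_k=c_\kappa^{-1}\int_{x_n=0}\frac{\varphi\zeta}{|x|^n}\big(2\kappa I+n\,\hat x\otimes\hat x+2e_n\otimes e_n\big)\,dx' .$$
Thus $(\Lambda_1-\Lambda_\theta)V=A_ka+O(b_km_k)$. But $\Lambda_1V=0$ and $\Lambda_\theta V=(I+O(b_k))(t_{k+1}-t_k)$. Hence
$$t_{k+1}=t_k-A_kJt_k+O(b_km_k). \tag{3.3}$$

The matrix $A_k$ is symmetric and block diagonal for the splitting $\mathbb R^{n-1}\times\mathbb R$. We claim that
$$cb_{k+1}I\le A_k\le Cb_kI. \tag{3.4}$$
The upper bound is clear. For the lower bound, let $y$, with $|y|=\frac18$, maximize $\varphi$ on $\overline{B'_{1/8}}$. Then $\varphi(y)\gtrsim\beta(\frac18)\ge b_{k+1}$. Every subgradient at $y$ is a nonnegative multiple of $y$. So $\varphi\ge\varphi(y)$ on the cap $\{x'\in B'_{1/2}:(x'-y)\cdot y\ge0\}$. On this cap $\zeta=1$, and the integral of $x'\otimes x'$ over it is at least $cI_{n-1}$. This proves (3.4).

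*Step 3: summation.* For small $\epsilon$, (3.3) and (3.4) give
$$|t'_{k+1}|\le(1-cb_{k+1})|t'_k|+Cb_km_k,\qquad |t_{k+1,n}|\le(1-c\kappa b_{k+1})|t_{k,n}|+Cb_km_k .$$
Fix $j$, and put
$$X=\sum_{k\le j}b_kN_k,\qquad Y=\kappa\sum_{k<j}b_{k+1}|t_{k,n}|.$$
Lemma 3.2 gives $\sum_{k\le j}m_k\lesssim N_0+X$. Summing the two recursions, we get
$$|t'_j|+\sum_{k<j}b_{k+1}|t'_k|\lesssim N_0+\epsilon X,\qquad |t_{j,n}|+Y\lesssim S_0+\epsilon X .$$
Since $N_{k+1}\lesssim N_k$, (3.2) yields
$$X\lesssim N_0+\sum_{k<j}b_{k+1}N_k\lesssim N_0+\epsilon X+Y .$$
For small $\epsilon$ we conclude that
$$S_j+X\lesssim S_0,\qquad N_j+X\lesssim N_0+\kappa S_0+Y.$$

We may assume $r_{j+1}<r\le r_j$. The first inequality gives (I). It also gives $Y\lesssim\kappa S_0\sum_{k=1}^jb_k\lesssim\kappa\,\tau(r,R)S_0$. Since $\kappa S_0\lesssim N_0$, the second inequality gives (II). ∎

## 4. Almost conical scales

Let $K\subsetneq\mathbb R^n_+$ be a nonempty open convex cone with vertex $0$, and let $\Sigma=K\cap\mathbb S_+$. Constants in this section may depend on $K$ and on the parameter $\kappa$ fixed with it.

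The first Dirichlet eigenvalue of $\mathbb S_+$ is $n-1$, so
$$\int_\Sigma|\nabla v|^2>(n-1)\int_\Sigma|v|^2\qquad\text{for }0\ne v\in H^1_0(\Sigma). \tag{4.1}$$
For scalar $w\in H_0^1(\Sigma)$ write, in this section only,
$$a=\int|\nabla w|^2,\qquad b=\int|w|^2,\qquad m=\frac1{|\mathbb S_+|}\Big|\int w\Big|^2\le b.$$
Then
$$a\ge2n(b-m),\quad\text{with equality only if }w=0. \tag{4.2}$$
To see this, extend $w$ by zero to $\mathbb S_+$, and then to the sphere by $w(-x)=w(x)$. Only spherical harmonics of even degree occur, and their smallest positive eigenvalue is $2n$. In the case of equality, the extension is the restriction of a polynomial and vanishes on an open subset of the sphere.

**Lemma 4.1.**

*(a) There is no solution in $K\cap B_1$ whose velocity is nonzero and homogeneous of degree $\lambda\in\mathbb C$ with $\operatorname{Re}\lambda\le1$.*

*(b) Let $u\in H^1(K\cap B_1)$ be real, homogeneous of degree one and zero on $\partial K$, with $\Delta u=\nabla p$ and $\operatorname{div}u=-1$. Then $p=c_*\log|x|+P(\hat x)$ with $c_*>0$.*

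*Proof.* Write $u=|x|^\lambda v(\hat x)$ and $w=\hat x\cdot v$, and let $v_T$ be the tangential part of $v$. We use
$$\operatorname{div}u=|x|^{\lambda-1}\big((\lambda+n-1)w+\operatorname{div}_{\mathbb S}v_T\big),\qquad \Delta(x\cdot u)=x\cdot\nabla p+2\operatorname{div}u. \tag{4.3}$$

First let $u$ be real, with $\lambda=1$ and $\operatorname{div}u=-g$ constant. Then $\nabla p$ has degree $-1$, so $x\cdot\nabla p$ is a constant $c_*$. By (4.3), $(\Delta_{\mathbb S}+2n)w=c_*-2g$ and $n\int w=-g|\Sigma|$. Multiplying the first equation by $w$ and using (4.2), we get
$$(2g-c_*)\frac{g|\Sigma|}n=2nb-a\le\frac{2g^2|\Sigma|^2}{n|\mathbb S_+|}.$$
For $g=1$ this gives $c_*\ge2(1-|\Sigma|/|\mathbb S_+|)>0$, which proves (b). For $g=0$ there is equality in (4.2), so $w=0$ and $c_*=0$.

Now consider (a). Let $s=\operatorname{Re}\lambda$. Finite energy forces $\gamma:=2s+n-2>0$. We may assume that $p=|x|^{\lambda-1}P(\hat x)$. This is automatic if $\kappa>0$. If $\kappa=0$ and $\lambda\ne1$, it holds after adding a constant to $p$. If $\kappa=0$ and $\lambda=1$, we have just proved it, together with $w=0$.

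Put $A=\int|\nabla v|^2$, $B=\int|v|^2$ and $X=\int P\overline w$. On $\Sigma$ we have, componentwise,
$$-\Delta_{\mathbb S}v-\lambda(\lambda+n-2)v+(\lambda-1)P\hat x+\nabla_{\mathbb S}P=0 .$$
Testing with $\overline v$ and using (4.3) gives
$$A-\lambda(\lambda+n-2)B+\gamma X+\kappa\int|P|^2=0. \tag{4.4}$$
Since $\operatorname{Re}[\lambda(\lambda+n-2)]\le n-1$, this contradicts (4.1) once we show that
$$\gamma\operatorname{Re}X+\kappa\int|P|^2\ge0. \tag{4.5}$$

Let $k=1+2\kappa$ and $h(\lambda)=(\lambda+1)(\lambda+n-1)$. If $\lambda=k$, then $\kappa=0$, $\lambda=1$ and $X=0$, so (4.5) holds. Otherwise, testing the second identity in (4.3) with $\overline w$ gives
$$X=\frac{a-h(\lambda)b}{k-\lambda}=(\lambda+k+n)b+\frac{a-h(k)b}{k-\lambda}.$$

If $\lambda$ is not real, the imaginary part of (4.4) gives $a-h(k)b=|k-\lambda|^2(B-b)$. Hence
$$\operatorname{Re}X=(s+k+n)b+(k-s)(B-b)\ge0.$$

If $\lambda$ is real, then $h(\lambda)\le2n$, and (4.2) gives $(k-\lambda)X\ge-h(\lambda)m$. Integrating the first identity in (4.3) gives $\kappa\int P=-(\lambda+n-1)\int w$. For $\kappa=0$ this means $m=0$, and (4.5) follows. For $\kappa>0$ it implies
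$$\kappa\int|P|^2\ge\frac{(\lambda+n-1)^2}\kappa\,m\ge\frac{\gamma h(\lambda)}{k-\lambda}\,m,$$
because $\gamma\le\lambda+n-1$, $\lambda+1\le2$ and $k-\lambda\ge2\kappa$. Again (4.5) follows. ∎

**Lemma 4.2.** *Let $D_j\subset\mathbb R^n_+$ be convex and open, with $|(D_j\triangle K)\cap B_1|\to0$, and let $\kappa_j\to\kappa$. Let $(u_j,\pi_j)$ be bounded in $H^1\times L^2$ on $D_j\cap B_1$. Assume that $u_j=0$ on $\partial D_j\cap B_1$ and*
$$\Delta u_j=\nabla\pi_j,\qquad\operatorname{div}u_j+\kappa_j\pi_j=-g_j,$$
*where the constants $g_j$ tend to $g$. After extension by zero, a subsequence converges weakly to a pair $(u,\pi)$ with the corresponding properties in $K$. Moreover $\nabla u_j\to\nabla u$ in $L^2(B_s)$ for $s<1$.*

*Proof.* By convexity, each compact subset of $K\cap B_1$ eventually lies in $D_j$. So the equations pass to the weak limit. The limit $u\in H^1(B_1)$ vanishes outside $K$. For $\chi\in C_c^\infty(B_1)$, testing with $\chi^2u_j$ gives
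$$\int\chi^2(|\nabla u_j|^2+\kappa_j\pi_j^2)=\int\big(\pi_ju_j\cdot\nabla\chi^2-\nabla u_j:(u_j\otimes\nabla\chi^2)-g_j\chi^2\pi_j\big).$$
The limit pair satisfies the same identity, and the right sides converge by Rellich's theorem. Both terms on the left are weakly lower semicontinuous, so each of them converges. ∎

**Lemma 4.3.** *For fixed $K$ and $\kappa$ there are $C_0,\alpha>0$ such that every solution in $K\cap B_1$ satisfies $N(s)\le C_0s^\alpha N(1)$ for $s\le1$.*

*When $\kappa=0$, there is also $c_*>0$ with the following property. If $u=0$ on $\partial K\cap B_1$, $\Delta u=\nabla\pi$, $\operatorname{div}u=-g$ is constant and $N(1)\le1$, then*
$$N(s)\le C_0(|g|+s^\alpha),\qquad|\bar\pi(s)-\bar\pi(1)-c_*g\log s|\le C_0. \tag{4.6}$$

*Proof.* The velocities of complex solutions form a Hilbert space with norm $N(1)$. The dilations $T_su=s^{-1}u(s\,\cdot)$ form a strongly continuous multiplicative semigroup on it, and $\|T_su\|=N(s)$. By Lemma 4.2, $T_{1/2}$ is compact.

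Suppose its spectral radius is at least one. Then it has an eigenvalue of modulus at least one, whose eigenspace is finite-dimensional and invariant under every $T_s$. An eigenvector of the generator on that space satisfies $T_su=s^{\lambda-1}u$ with $\operatorname{Re}\lambda\le1$. This contradicts Lemma 4.1(a), and the first assertion follows.

If $g=0$, the bounds (4.6) follow, because $|\bar\pi(s')-\bar\pi(s)|\lesssim N(s)$ for $s/2\le s'\le s$. If pairs with $g\neq0$ exist, fix one with $g=1$ and call its velocity $u^0$. Each $T_su^0-u^0$ is the velocity of a solution. Hence $T_{1/2}^ju^0$ converges to a field $u_*$ fixed by all $T_s$. Its pressure $p_*$ is described by Lemma 4.1(b). Apply the case $g=0$ to $(u-gu_*,\pi-gp_*)$, noting that $|g|\lesssim1$. ∎

**Proposition 4.4.** *Given $K$ and $\kappa_*\in[0,\kappa_0]$, there are $\delta,C>0$ such that (I) and (II) hold whenever*
$$|\kappa-\kappa_*|\le\delta\quad\text{and}\quad|(s^{-1}\Omega\,\triangle\,K)\cap B_1|\le\delta\ \text{ for all }s\in[r,R].$$

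*Proof.* Suppose $\kappa_*>0$. Lemmas 4.2 and 4.3 give $\rho<1$ such that, for small $\delta$, $N(\rho s)\le\frac12N(s)$ for $s\in[r,R]$. Here $S\lesssim N$, so (I) and (II) follow.

Suppose $\kappa_*=0$. Put $A=C_0+3$, and choose $\rho$ with $AC_0\rho^\alpha\le1$ and $c_*\log(1/\rho)\ge AC_0$. We claim that, for small $\delta$ and $s\in[r,R]$,
$$\begin{aligned}N(\rho s)&\le\tfrac12N(s)+A\kappa|\bar p(s)|,\\ |\bar p(\rho s)|+AN(\rho s)&\le|\bar p(s)|+(A-1)N(s).\end{aligned} \tag{4.7}$$

If not, take counterexamples with $\delta\to0$, normalized so that $s=1$ and $N_j(1)=1$. Apply Lemma 4.2 with $\pi_j=p_j-\bar p_j(1)$ and $g_j=\kappa_j\bar p_j(1)$, which are bounded by (2.1). By (4.6),
$$\lim N_j(\rho)\le C_0|g|+1/A .$$
Moreover,
$$\limsup\big(|\bar p_j(\rho)|-|\bar p_j(1)|\big)\le C_0-c_*|g|\log(1/\rho).$$
For $g=0$ this follows from (4.6) and the triangle inequality. For $g\ne0$, the numbers $\bar p_j(1)$ tend to infinity with the sign of $g$. The difference then tends to $\operatorname{sgn}(g)\bar\pi(\rho)$, and (4.6) applies again. By the choice of $A$ and $\rho$, both inequalities in (4.7) hold for large $j$. This contradiction proves the claim.

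Sum (4.7) over the radii $\rho^kR\ge r$. The second inequality gives (I). The first then gives (II), since $\beta\ge c$ on $[r,R]$ and so $\log(R/r)\lesssim\tau(r,R)$. ∎

## 5. Proof of Theorem 2.1

We claim that there are uniform $\delta,C>0$ such that (I) and (II) hold whenever $\beta(R)-\beta(r)\le\delta$.

Otherwise, take counterexamples with $\delta=1/j$ and $C=j$, and rescale them to domains $D_j$ with $R_j=1$. Necessarily $r_j\to0$. Along a subsequence, $\kappa_j\to\kappa_*$ and $D_j\cap B_1$ converges in measure to a nonempty open convex set. Since $D_j\subset s^{-1}D_j$ for $s\le1$,
$$|(s^{-1}D_j\,\triangle\,D_j)\cap B_1|=|B_1|\,(\beta_j(1)-\beta_j(s))\to0$$
uniformly for $s\in[r_j,1]$. Hence the limit is $K\cap B_1$ for a convex cone $K$. If $K=\mathbb R^n_+$, this contradicts Proposition 3.3. Otherwise it contradicts Proposition 4.4. The claim follows.

Since $\beta$ is continuous, monotone and bounded, any interval splits into at most $1+1/\delta$ intervals of this kind. Thus (I) and (II) hold for all $0<r\le R\le1$.

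By (I) and (2.1), $\kappa S(r)\lesssim N(s)$ for $r\le s\le R$. So (I) gives $\kappa\,\tau(r,R)S(r)\lesssim S(R)$. Iterating over intervals on which $\kappa\tau$ equals a large constant, we obtain
$$S(r)\lesssim e^{-c\kappa\tau(r,R)}S(R). \tag{5.1}$$

Next suppose $\tau(r,R)=T$. By (II), some $s\in[r,R]$ satisfies $N(s)\le CT^{-1}N(R)+C\kappa S(R)$. Apply (II) on $[r,s]$. For a large fixed $T$ this gives
$$N(r)\le\tfrac12N(R)+C\kappa S(R).$$
Iterate this inequality using (5.1), and use (II) on the last incomplete interval. After decreasing $c$, we get for all $r\le R$
$$N(r)\lesssim e^{-c\tau(r,R)}N(R)+\kappa e^{-c\kappa\tau(r,R)}S(R).$$
Since $\kappa S\lesssim N\le S$, the theorem follows. ∎

**Corollary 5.1.** *Let $x\in\Omega$, $R\le1$ and $D=\Omega\cap B(x,R)$. If $(u,p)$ solves the homogeneous system in $D$ and $u=0$ on $\partial\Omega\cap B(x,R)$, then*
$$|\nabla u(x)|\lesssim R^{-n/2}\|\nabla u\|_{L^2(D)},\qquad|p(x)|\lesssim R^{-n/2}\|\nabla u\|_{L^2(D)}+R^{-n}\|p\|_{L^1(D)}.$$

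*Proof.* Let $d=\operatorname{dist}(x,\partial\Omega)$. If $d\ge R/8$, use (F1) and (F2). Otherwise use interior estimates in $B(x,d)$, followed by Theorem 2.1 at a nearest boundary point, with radii $2d$ and $R/2$. ∎

## 6. Proof of Theorem B

Let $TF=\nabla u$, where $u$ solves (1.1) with $f=-\operatorname{div}F$. The operator $T$ is a symmetric contraction on $L^2(\Omega)$.

Shen's theorem [17, Theorem 3.3] gives $L^q$ boundedness, for $2<q<\infty$, of any $L^2$-bounded operator on a Lipschitz domain with the following property: if $F=0$ on a ball $2B$, then $\sup_{\Omega\cap B}|TF|$ is controlled by the $L^2$ mean of $TF$ on $\Omega\cap2B$. Corollary 5.1 provides this property. Duality covers $q<2$, and (F1) bounds the pressure. This proves the second assertion.

Now fix $x\in\Omega$. If $\Phi$ is supported in $B(x,R/2)$, Corollary 5.1 gives $|T\Phi|\lesssim R^{-n/2}\|\Phi\|_2$ outside $B(x,R)$. By symmetry, if $F=0$ on $B(x,R)$, then
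$$\|TF\|_{L^2(\Omega\cap B(x,R/2))}\lesssim R^{-n/2}\|F\|_1.$$
A second use of the corollary gives $|TF(x)|\lesssim R^{-n}\|F\|_1$. By dyadic decomposition,
$$|TF(x)|\lesssim\int_\Omega\frac{|F(z)|}{|z-x|^n}\,dz\qquad\text{if $F$ vanishes near }x. \tag{6.1}$$

Let $I_1|f|(x)$ denote the integral in (1.2). By the interior estimate with $s>n$ and (F1), the contribution of $f1_{B(x,\rho)}$ to $\nabla u(x)$ and $p(x)$ tends to zero with $\rho$. So we may assume that $f$ vanishes near $x$. Put
$$F(z)=-\int_0^1f(x+t(z-x))\otimes(z-x)\,t^{n-1}dt .$$
Then $-\operatorname{div}F=f$, and $F$ vanishes near $x$. A change of variables in (6.1) gives
$$|\nabla u(x)|\lesssim I_1|f|(x)\int_0^1t^{n-2}dt .$$
This proves the gradient bound at every point and for every bounded $f$.

For the pressure, use the Newtonian potential to write $f=\operatorname{div}F_1$ with $|F_1|\lesssim I_1|f|$. Then $\nabla p=\operatorname{div}(\nabla u+F_1)$. The weak-type bound for $I_1$ and (F1) give $\|p\|_{L^{n/(n-1),\infty}}\lesssim\|f\|_1$. If $f=0$ on $B(x,R)$, Corollary 5.1 in $B(x,R/2)$ now gives $|p(x)|\lesssim R^{1-n}\|f\|_1$. A dyadic decomposition finishes the proof. ∎

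## 7. Proof of Theorem A

We now write $\beta_\xi$ and $\tau_\xi$ to show the base point $\xi\in\partial\Omega$. Surface measure is denoted by $\sigma$.

**Lemma 7.1.** *There are constants $r_0>0$, $L\ge2$ and a measure $\mu$ on $\partial\Omega$, of mass $\lesssim1$, such that for $\xi,y\in\partial\Omega$:*

*(a) $\mu(B(\xi,r))\lesssim r^{n-2}\beta_\xi(Lr)$ for all $r>0$;*

*(b) $\beta_\xi(r)\lesssim r^{2-n}\mu(B(\xi,Lr))$ for $r\le r_0$;*

*(c) $\beta_y(r)\lesssim\beta_\xi(2L^2r)$ whenever $|y-\xi|\le r$.*

*Proof.* Cover $\partial\Omega$ by boundedly many balls $B_i$ of radius $c$ such that, in $10B_i$, the domain is the epigraph of a convex function $\varphi_i$ with bounded Lipschitz constant. Lift the measure $\Delta\varphi_i\ge0$ to the graph and restrict it to $2B_i$. Let $\mu$ be the sum of these measures.

In one chart, let $\xi'=0$, and subtract from $\varphi_i$ a supporting affine function at $0$. Call the result $\psi\ge0$. For small $r$,
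$$\int_{B'_{cr}}\psi\le|B_r|\,\beta_\xi(r)\le\int_{B'_r}\psi .$$
Testing against a cutoff gives $\Delta\psi(B'_r)\lesssim r^{-2}\int_{B'_{2r}}\psi$. The spherical mean $m(r)$ of $\psi$ is convex and vanishes at $0$, so
$$m(r)\le rm'(r-)\lesssim r^{3-n}\Delta\psi(B'_r).$$
These inequalities prove (a) and (b) for $r\le r_0$.

Enlarge $L$ so that $Lr_0\ge2$. Then $\beta_\xi(Lr)\ge\frac14$ for $r\ge r_0$, so (a) and (c) are trivial in that range. For $r\le r_0$, (c) follows from (b) and (a). ∎

Extend $f$ by zero and define
$$\Phi_\xi(r)=r^{1-n}\int_{B(\xi,r)}|f|,\qquad W_\xi(r)=\int_r^\infty\Gamma(\tau_\xi(r,s))\,\Phi_\xi(s)\frac{ds}s .$$
Multiplying either argument of $\tau$ by a fixed factor changes $\tau$ by $O(1)$, and so changes $\Gamma(\tau)$ by a bounded factor. In particular, each of $g=\beta,\Phi,W$ satisfies
$$g_\xi(r)\lesssim g_\xi(r')\qquad\text{for }r\le r'\le Cr. \tag{7.1}$$
Put
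$$\|g\|_*^q=\int_{\partial\Omega}\int_0^\infty\Big(\frac{g_\xi(r)}r\Big)^qdr\,d\sigma(\xi).$$

**Lemma 7.2.** *For $1<q\le2$, we have $\|\Phi\|_*+\|\beta W\|_*\lesssim\|f\|_q$.*

*Proof.* Let $x_*$ be the centre of a largest ball in $\Omega$. The map $(\xi,r)\mapsto\xi+r(\xi-x_*)$ is injective and has Jacobian at least $c$. The quantity $\Phi_\xi(r)/r$ is controlled by the Hardy–Littlewood maximal function of $f$ at the image point. This bounds $\|\Phi\|_*$.

In $\|\beta W\|_*^q$, the range $r>r_0$ contributes $\lesssim\|f\|_1^q$. Let $r\le r_0$, $y\in\partial\Omega\cap B(\xi,Lr)$ and $L_1=2L^3$. By Lemma 7.1(c), for $s\ge r$,
$$\beta_\xi(r)\lesssim\beta_y(L_1r),\qquad\tau_y(L_1r,L_1s)\lesssim1+\tau_\xi(r,s).$$
Also $\Phi_\xi(s)\lesssim\Phi_y(L_1s)$. Hence $W_\xi(r)\lesssim\widetilde W_y(L_1r)$, where $\widetilde W$ is defined using $\widetilde\Gamma=\Gamma(c'\,\cdot)$ for a small $c'>0$.

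Apply Lemma 7.1(b) to one factor $\beta_\xi(r)$, use Fubini's theorem, and rescale $r$. It remains to estimate
$$\mathcal J=\int\!\!\int_0^\infty\beta_y(r)^{q-1}\,\widetilde W_y(r)^q\,r^{2-q}\frac{dr}r\,d\mu(y).$$

Since $\int_0^\infty\widetilde\Gamma\lesssim1$, taking $\tau$ as the variable of integration gives
$$\int_r^\infty\widetilde\Gamma(\tau_y(r,s))\,\beta_y(2Ls)\frac{ds}s\lesssim1,\qquad\int_0^s\widetilde\Gamma(\tau_y(r,s))\,\beta_y(r)\frac{dr}r\lesssim1 .$$
On the support of $\mu$ we have $0<\beta_y\le1$. As $q\le2$, the first bound and Hölder's inequality imply
$$\widetilde W_y(r)^q\lesssim\int_r^\infty\widetilde\Gamma(\tau_y(r,s))\frac{\Phi_y(s)^q}{\beta_y(2Ls)}\frac{ds}s .$$
The second bound and Hölder's inequality imply
$$\int_0^s\widetilde\Gamma(\tau_y(r,s))\,\beta_y(r)^{q-1}r^{2-q}\frac{dr}r\lesssim s^{2-q}.$$
Therefore
$$\mathcal J\lesssim\int_0^\infty s^{1-q}\int\frac{\Phi_y(s)^q}{\beta_y(2Ls)}\,d\mu(y)\,ds .$$

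The range $s>1$ contributes $\lesssim\|f\|_1^q$, because $nq>2$. For $s\le1$, average the inequality $\Phi_y(s)^q\lesssim\Phi_\xi(2s)^q$ over $\xi\in\partial\Omega\cap B(y,s)$, and use Lemma 7.1(a). The inner integral is then at most
$$\frac Cs\int_{\partial\Omega}\Phi_\xi(2s)^q\int_{B(\xi,s)}\frac{d\mu(y)}{\mu(B(y,2s))}\,d\sigma(\xi)\le\frac Cs\int_{\partial\Omega}\Phi_\xi(2s)^q\,d\sigma(\xi).$$
Thus $\mathcal J\lesssim\|\Phi\|_*^q+\|f\|_1^q\lesssim\|f\|_q^q$. ∎

*Proof of Theorem A.* Let $x\in\Omega$, $d=\operatorname{dist}(x,\partial\Omega)$ and $B=B(x,d/8)$. Let $u^0$ be the solution with force $f1_{B(x,d/2)}$. By (F2) and (1.2),
$$\|\nabla^2u^0\|_{L^q(B)}\lesssim\|f\|_{L^q(B(x,d/2))}.$$
Fix any $\xi\in\partial\Omega\cap B(x,2d)$. By (1.2) and interior estimates, the rest of the force in $B(\xi,8d)$ contributes at most $Cd^{-1}\Phi_\xi(8d)$ to $|\nabla^2u|$ on $B$.

For $j\ge2$ let $R_j=2^jd$, and let $u_j$ be the solution whose force is $f$ restricted to $\{2R_j\le|y-\xi|<4R_j\}$. Only indices with $R_j\le1$ occur. With its pressure, $u_j$ is a solution in $\Omega\cap B(\xi,R_j)$, and (1.2) gives $S(R_j)\lesssim\Phi_\xi(4R_j)$.

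Interior estimates give $d\sup_B|\nabla^2u_j|\lesssim E(4d)$. Iterating Lemma 3.2 and inserting Theorem 2.1, we find
$$E(4d)\lesssim\Phi_\xi(4R_j)\bigg[\Big(\frac d{R_j}\Big)^{3/4}+\int_{4d}^{R_j}\Big(\frac ds\Big)^{3/4}\beta_\xi(Cs)\,\Gamma(\tau_\xi(s,R_j))\frac{ds}s\bigg].$$
Sum over $j$ and use (7.1). This gives $d\sup_B|\nabla^2(u-u^0)|\lesssim H_\xi(d)$, where
$$H_\xi(r)=\int_r^\infty\Big(\frac rs\Big)^{3/4}\big(\Phi_\xi+\beta_\xi W_\xi\big)(s)\frac{ds}s .$$
Since $H_\xi(d)\lesssim H_\xi(r)$ for $d/2\le r\le d$, averaging in $\xi$ and $r$ yields
$$\int_B|\nabla^2u|^q\lesssim\int_{B(x,d/2)}|f|^q+\int_{\partial\Omega\cap B(x,2d)}\int_{d/2}^d\Big(\frac{H_\xi(r)}r\Big)^qdr\,d\sigma(\xi).$$

Sum over a Whitney covering of $\Omega$ by such balls $B$. The regions on the right have bounded overlap, so $\|\nabla^2u\|_q\lesssim\|f\|_q+\|H\|_*$. By Minkowski's inequality and Lemma 7.2,
$$\|H\|_*\le\|\Phi+\beta W\|_*\int_1^\infty t^{\frac14-\frac1q}\frac{dt}t\lesssim\|f\|_q .$$
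Finally, $\nabla p=f+\Delta u$. ∎

## 8. Proof of Theorem C

We use the theorem of Geng and Shen [7] that the Helmholtz projection of a bounded convex domain is bounded on $L^s$ for all $1<s<\infty$. As in [9], we separate scales above and below $|\lambda|^{-1/2}$. The large scales are treated by the approximation method of Caffarelli–Peral [4] and Shen [17]. Constants may now depend on $\Omega$ and $\vartheta$.

By duality, assume $q>2$, and let $f$ be bounded. Replace $u$ by $\lambda u$, so that
$$u-\lambda^{-1}\Delta u+\nabla p=f.$$
Put $\epsilon=|\lambda|^{-1/2}$ and $G=|u|+\epsilon|\nabla u|$. Testing with $\overline u$ gives $\|G\|_2\lesssim\|f\|_2$.

Iterating Theorem B and Sobolev's inequality shows that $u$ is Lipschitz, and also proves $\|u\|_q\lesssim\|f\|_q$ when $\epsilon\ge1$. So assume $\epsilon<1$. Extend $u$ and $f$ by zero, write $\langle g\rangle_{x,r}$ for the mean of $g$ on $B(x,r)$, and fix $q_1>q$.

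**Step 1: approximation at large scales.** *For each $\delta\in(0,1)$ there is $L\ge1$ with the following property. If $x\in\Omega$, $L\epsilon\le r\le1$ and $f=0$ on $B(x,4r)$, then $G\le G_1+G_2$ on $B(x,r)$, where*
$$\langle G_1^2\rangle_{x,r}\le\delta\langle G^2\rangle_{x,4r},\qquad\langle G_2^{q_1}\rangle_{x,r}^{2/q_1}\le C\langle G^2\rangle_{x,4r},$$
*and $C$ does not depend on $\delta$.*

Rescale to $x=0$ and $r=1$, so that now $\epsilon\le1/L$. Let $D=\Omega\cap B_4$ and normalize $\|G\|_{L^2(D)}=1$. Take the Helmholtz decomposition $u=w+\nabla k$ in $L^2(D)$, with $\int_Dk=0$. On $D$ put $G_1=|w|+\epsilon|\nabla u|$ and $G_2=|\nabla k|$.

The function $k$ is harmonic, with zero Neumann data on $\partial\Omega\cap B_4$. Let $\chi\in C_c^\infty(B_\rho)$ with $1\le\rho\le4$, and let $\mathcal B$ be Bogovskii's operator on $\Omega\cap B_\rho$. Then $\nabla(\chi k)$ is the gradient part of $k\nabla\chi+\mathcal B(\nabla\chi\cdot\nabla k)$ in the Helmholtz decomposition on $\Omega$. Applying [7] and Sobolev's inequality finitely many times, with shrinking cutoffs, gives $\|\nabla k\|_{L^{q_1}(\Omega\cap B_1)}\le C$.

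It remains to show that $\|G_1\|_{L^2(B_1)}\to0$ along any sequence of such configurations with $\epsilon\to0$. We may assume that $D$ converges to a convex domain $D_\infty$. Any weak limit of $w$ is divergence free in $\mathbb R^n$ and supported in $\overline{D_\infty}$, so it lies in $L^2_\sigma(D_\infty)$. For solenoidal $v\in C_c^\infty(D_\infty)$, the equation gives $\int w\cdot v=\int u\cdot v=O(\epsilon)$. Hence $w\rightharpoonup0$.

Take $\chi\in C_c^\infty(B_4)$ equal to one on $B_1$, and put $z=\mathcal B(u\cdot\nabla\chi^2)$ on $D$. Test the equation with the conjugate of the solenoidal field $\chi^2u-z$. This gives
$$\int\chi^2|w|^2+\lambda^{-1}\int\chi^2|\nabla u|^2=\int w\cdot\overline{(k\nabla\chi^2+z)}+O(\epsilon).$$
The functions $k$ and $z$ have extensions bounded in $H^1(B_4)$, so the right side tends to zero by Rellich's theorem. Since $|\arg\lambda|\le\vartheta<\pi$, both terms on the left tend to zero. This proves Step 1.

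**Step 2: a maximal function estimate.** Let $f$ be general, $x\in\mathbb R^n$ and $r\ge t:=L\epsilon$. We claim that $G\le G_1+G_2$ on $B(x,r)$, with
$$\langle G_1^2\rangle_{x,r}\lesssim\langle\delta G^2+|f|^2\rangle_{x,9r},\qquad\langle G_2^{q_1}\rangle_{x,r}^{2/q_1}\lesssim\langle G^2+|f|^2\rangle_{x,9r}. \tag{8.1}$$
We may assume that there is a point $x_1\in\Omega\cap B(x,r)$. If $2r>1$, take $G_1=G$. Otherwise split $f$ along $\partial B(x_1,8r)$. Use the $L^2$ estimate for the inner part, and Step 1 on $B(x_1,2r)$ for the outer part. This gives (8.1).

Let $M_tg(x)=\sup_{r>t}\langle g\rangle_{x,r}$. For large $A$ and every $\alpha>0$, we claim that
$$\big|\{M_tG^2>A\alpha,\ M_t|f|^2\le\delta\alpha\}\big|\le C(\delta+A^{-q_1/2})\,\big|\{M_tG^2>\alpha\}\big|. \tag{8.2}$$
Let $Q$ be a Whitney cube of $\{M_tG^2>\alpha\}$, with diameter $\ell$. On balls centred in $Q$ of radius greater than $\max(t,\ell)$, the mean of $G^2$ is at most $C\alpha$. Suppose that $Q$ meets the set on the left at a point $x$. Then $\ell>t$, and only radii at most $\ell$ matter. Apply (8.1) on $B(x,2\ell)$, followed by the weak-type bounds for the maximal function. Summing over $Q$ proves (8.2).

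The function $M_tG^2$ is bounded and is $O(|x|^{-n})$ at infinity, so it lies in $L^{q/2}$. Integrate (8.2) against $\alpha^{q/2-1}d\alpha$, choosing first $A$ large and then $\delta$ small. This fixes $L$ and gives $\|M_tG^2\|_{q/2}\lesssim\|f\|_q^2$. Consequently, for every $\eta\in(0,1]$,
$$\|M_{\eta\epsilon}G^2\|_{q/2}\le C_\eta\|f\|_q^2. \tag{8.3}$$

**Step 3: small scales.** The field $u$ solves the stationary Stokes system with force $\lambda(f-u)$. For $y\in\Omega$, subtract the solution of the Dirichlet problem with this force in the convex domain $\Omega\cap B(y,\epsilon)$. Apply Theorem B and the energy estimate to that solution, and Corollary 5.1 to the difference. This gives
$$\epsilon^2|\nabla u(y)|^2\lesssim M_\epsilon G^2(y)+M_0|f-u|^2(y).$$
By (8.3), $\epsilon\|\nabla u\|_q\lesssim\|f\|_q+\|u\|_q$. Comparing $u$ with its means on balls of radius $\eta\epsilon$, and using (8.3) again, we obtain
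$$\|u\|_q\le\eta\epsilon\|\nabla u\|_q+C_\eta\|f\|_q\le C\eta\|u\|_q+C'_\eta\|f\|_q .$$
Choosing $\eta$ small finishes the proof. ∎
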